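\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\rmd}{\,{\rm d}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Haus}{\mathscr{H}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title{A uniform dimension gap in nonlinear potential theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $1<p<\infty$, the $p$-harmonic measure of an arbitrary open subset of $\R^n$ has Hausdorff dimension at most $n-b$, with an explicit constant $b>0$ that does not depend on $n$. The result holds for all equations of $p$-Laplace type with measurable coefficients. In each fixed dimension, we also bound the gap from below by a negative power of the ellipticity ratio.
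\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and the main result}

Let $n\geq2$, $1<p<\infty$ and $\Lambda\geq1$, and let $\A:\R^n\times\R^n\to\R^n$ be a Carath\'eodory map such that
\begin{equation}
\label{eq:structure}
\A(x,\xi)\cdot\xi\,\geq\,|\xi|^p\qquad\hbox{and}\qquad|\A(x,\xi)|\,\leq\,\Lambda\,|\xi|^{p-1}.
\end{equation}
The model case is $\A(x,\xi)=|\xi|^{p-2}\xi$, which gives the $p$-Laplacian and has $\Lambda=1$. Given two open sets $\Om\subset D\subset\R^n$, we study the nonnegative weak solutions $u\in W^{1,p}_{\rm loc}(D)$ of
\begin{equation}
\label{eq:pb}
\left\{
\begin{array}{rcll}
\dive\A(x,\na u)&=&0&\hbox{in }\ \Om\,,\\
u&=&0&\hbox{on }\ D\setminus\Om\,.
\end{array}
\right.
\end{equation}
The second condition means that $\zeta u\in W^{1,p}_0(\Om)$ for every $\zeta\in C^\infty_c(D)$, where $W^{1,p}_0(\Om)$ is the closure of $C^\infty_c(\Om)$ in $W^{1,p}(\R^n)$. Nothing is assumed about $\pa\Om$, which may have positive volume. Each solution determines a nonnegative Radon measure $\mu$ on $D$, supported on $D\cap\pa\Om$, through the formula
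\begin{equation}
\label{eq:riesz}
\int\zeta\rmd\mu\,=\,-\int\A(x,\na u)\cdot\na\zeta\rmd x\,,\qquad\zeta\in C^\infty_c(D)\,.
\end{equation}
We call $\mu$ the \emph{Riesz measure} of $u$. For the Green function of the Laplacian it is the harmonic measure, and for the $p$-Laplacian it is known as the $p$-harmonic measure associated with $u$. The problem is to bound from above the number
\[
\dim\mu\,=\,\inf\big\{\dim_{\Haus}E\ :\ E\subset D\hbox{ Borel},\ \mu(D\setminus E)=0\big\}\,.
\]

For harmonic measure in the plane one has $\dim\mu\leq1$, by the theorems of Makarov~\cite{Mak} and of Jones and Wolff~\cite{JW}. The bound $n-1$ fails in space, as Wolff showed in~\cite{Wol}, but Bourgain~\cite{Bou} proved that $\dim\mu\leq n-b_n$ for some $b_n>0$. Badger and Genschaw~\cite{BG} made Bourgain's argument effective. They obtained $b_3\geq10^{-15}$ and a lower bound of order $n^{-2n(n-1)}/\log n$ for large $n$.

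The study of the nonlinear problem was started by Bennewitz and Lewis~\cite{BL} for planar domains bounded by quasicircles, and it was extended to simply connected planar domains in~\cite{LNP}. In space, the range $p\geq n$ is well understood for the $p$-Laplacian. After the work of Lewis, Nystr\"om and Vogel~\cite{LNV} on Reifenberg flat domains, Akman, Lewis and Vogel~\cite{ALV} proved that $\mu$ is carried by a set of $\sigma$-finite $\Haus^{n-1}$-measure when $p>n$, and also when $p=n$ if the boundary is uniformly fat. These proofs use the fact that $\log|\na u|$ is a subsolution of the linearized equation, which is false for $p<n$. In the range $1<p<n$, $p\neq2$, we know of no published counterpart of Bourgain's theorem for arbitrary open sets.

Our main result provides such a counterpart for the whole class~\eqref{eq:structure}, with a gap that stays bounded away from zero as $n\to\infty$.

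\begin{theorem}[Dimension Gap Theorem]
\label{thm:main}
Let $u$ be a nonnegative solution to problem~\eqref{eq:pb}, let $\mu$ be its Riesz measure, and set
\begin{equation}
\label{eq:kappa}
\kappa\,=\,\Lambda\,\frac{p^{3/2}}{p-1}\,.
\end{equation}
Let $b$ be either of the following numbers.
\begin{itemize}
\item[(i)] \underline{Uniform gap.} \ $b=\exp(-3000\,\kappa^2)$.
\smallskip
\item[(ii)] \underline{Polynomial gap.} \ $b=(400\,\kappa)^{-4n}$.
\end{itemize}
Then
\begin{equation}
\label{eq:density}
\limsup_{r\to0}\,\frac{\mu(B(x,r))}{r^{\,n-b}}\,=\,+\infty\qquad\hbox{for $\mu$-almost every $x$.}
\end{equation}
In particular, $\mu$ is carried by a Borel set of vanishing $\Haus^{n-b}$-measure, and $\dim\mu\leq n-b$.
\end{theorem}

\begin{remark}
Some dependence on $\Lambda$ is unavoidable. Sweezy~\cite{Sw1,Sw2} constructed linear uniformly elliptic operators whose elliptic measures have dimension arbitrarily close to $n$. Moreover, one cannot take $b=1$ even for the $p$-Laplacian, since for $1<p<2$ there are snowflake domains with $\dim\mu>n-1$, see~\cite{BL,LNV}.
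\end{remark}

\begin{remark}
We do not assume that $\A$ is monotone or homogeneous in $\xi$. The proof uses no comparison principle, no Harnack inequality and no H\"older estimate. This matters for both parts of the statement, because the constants of the De Giorgi--Nash--Moser theory depend on $n$, and for $n\geq3$ they are exponential in a power of $\Lambda$.
\end{remark}

\begin{remark}
The name \emph{$p$-harmonic measure} is used here as in~\cite{BL,LNV}. It should not be confused with the nonadditive set function that carries the same name in~\cite{HKM}.
\end{remark}

\subsection{Potential theoretic implications}
\label{sub:implications}

We record three applications, whose proofs are given in Section~\ref{sec:consequences}. The first one says that the equilibrium charge of a nonlinear condenser always concentrates on a set of definite codimension.

\begin{corollary}[Equilibrium measures]
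\label{cor:equilibrium}
Let $F$ be a compact subset of a bounded open set $D\subset\R^n$, and let $1<p<\infty$. Then the $p$-capacitary measure of $F$ relative to $D$ is carried by a set of Hausdorff dimension at most
\[
n-\exp\Big(-\frac{3000\,p^3}{(p-1)^2}\Big)\,.
\]
\end{corollary}

The second one concerns linear operators with rough, possibly nonsymmetric, coefficients.

\begin{corollary}[Elliptic measures]
\label{cor:elliptic}
Let $A$ be a measurable field of real matrices on $\R^n$, with $A\xi\cdot\xi\geq|\xi|^2$ and $|A\xi|\leq\Lambda|\xi|$. Then the elliptic measure of $\dive(A\na\,\cdot\,)$ in any bounded domain is carried by a set of Hausdorff dimension at most
\[
n-\max\big\{\exp(-24000\,\Lambda^2)\,,\ (1200\,\Lambda)^{-4n}\big\}\,.
\]
\end{corollary}

The third one is a substitute for the Hopf Lemma that requires no regularity of the boundary or of the coefficients. For $p=2$ it shows that the order of vanishing at a typical boundary point is at most $2-b$.

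\begin{corollary}[Order of vanishing]
\label{cor:vanishing}
In the setting of Theorem~\ref{thm:main}, for $\mu$-almost every $x$ one has
\[
\limsup_{r\to0}\ r^{-\frac{p-b}{p-1}}\,\bigg(r^{-n}\int_{B(x,r)}u^p\rmd y\bigg)^{1/p}=\,+\infty\,.
\]
\end{corollary}

\subsection{Outline of the argument}

Let $q=p/(p-1)$, and suppose that a portion $\nu$ of $\mu$ has dimension $n-\beta$, with $\beta$ small. We denote by $\rho_j$ the Gaussian average of $\nu$ at the scale $r_j=2^{-j}$, and we look at $J$ consecutive scales, with $J\to\infty$. Since the flux of $\A(x,\na u)$ through the level sets of $u$ is conserved, every dyadic layer $\{t<u<2t\}$ gives essentially the same contribution to the $p$-energy of $u^{1/q}$. Thus the energy available on $J$ scales grows linearly in $J$, and the slope does not depend on $n$.

By scaling, the natural size of $u^{1/q}$ at the scale $r_j$ is $r_j\rho_j^{1/p}$. Up to technical modifications, the proof consists in estimating in two ways the average over $j$ of the $\rho_j$-measure of the set
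\[
A_j\,=\,\big\{u^{1/q}>r_j\,\rho_j^{1/p}\big\}\,.
\]
First, we prove that the quantity
\[
j\,\longmapsto\,\int\log^+\bigg(\frac{u^{1/q}}{M\,r_j\,\rho_j^{1/p}}\bigg)\,\rho_j\rmd y
\]
is nondecreasing, up to errors that are small on average when $M$ is large and $\beta$ is small. The remainder in this formula shows that $A_j$ has small $\rho_{j+k}$-measure when $k$ is large. As the entropy of $\rho_j$ grows slowly, $\rho_j$ and $\rho_{j+k}$ are close in $L^1$, and so $A_j$ has small $\rho_j$-measure as well. Second, we prove that this measure cannot be too small. Indeed, where $A_j$ is very sparse, $u^{1/q}$ obeys a Hardy inequality with a very small constant, and then the available energy is not enough to carry the flux to the boundary. The comparison of the two estimates bounds $\beta$ from below. In the proof of part (i), the dimension only enters through terms of order $o(J)$.

Several of the tools have well known ancestors. The use of entropy increments along the scales, and of the approximate invariance forced by small increments, follows ideas of Hochman and Shmerkin~\cite{Hoc,HS}. Lemma~\ref{lem:maximal} is an instance of the method of rotations, which gives dimension-free bounds as in~\cite{DR}. The estimate of the jumps in Proposition~\ref{prop:monotonicity} is modelled on an inequality of Nguyen~\cite{Ngu}. Finally, inequality~\eqref{eq:hardy} is a Gaussian version of the pointwise Hardy inequalities of Haj\l asz~\cite{Haj} and of Kinnunen and Martio~\cite{KM}. A link between Hardy inequalities and gaps in the dimension of the boundary itself was found by Koskela and Zhong~\cite{KZ}.

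\subsection{Comments and open questions}

The numerical constants in Theorem~\ref{thm:main} are far from optimal, and for the Laplacian in dimension three the bound in~\cite{BG} is better than ours. We note, however, that a uniform gap is incompatible, for large $n$, with the value $1/(n-1)$ conjectured by Bishop~\cite{Bis} for the optimal gap of harmonic measure.

We do not determine the optimal gap for any $p<n$. In view of~\cite{ALV}, one may expect that for the $p$-Laplacian it tends to $1$ as $p\to\infty$, uniformly in $n$, whereas our bound deteriorates in this limit. It would also be interesting to know whether a gap that is uniform in $n$ must be exponentially small in a power of $\Lambda$.

\subsection{Organization of the paper}

In Section~\ref{sec:gauss} we reduce Theorem~\ref{thm:main} to a statement about Gaussian averages, Theorem~\ref{thm:gauss}, and we collect three preliminary estimates. Section~\ref{sec:integral} contains the two integral inequalities described above, Corollary~\ref{cor:first} and Proposition~\ref{prop:second}, followed by the proof of Theorem~\ref{thm:gauss}. The corollaries of Subsection~\ref{sub:implications} are derived in Section~\ref{sec:consequences}.

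\section{A reformulation in terms of Gaussian averages}
\label{sec:gauss}

\subsection{The Riesz measure}

From now on $q=p/(p-1)$, so that $\kappa=\Lambda q\sqrt p$. We write $X=\A(x,\na u)$. Then $X\in L^q_{\rm loc}(D)$ and
\begin{equation}
\label{eq:X}
X\cdot\na u\,\geq\,|\na u|^p\,,\qquad|X|\,\leq\,\Lambda\,|\na u|^{p-1}.
\end{equation}
In particular, $X=0$ almost everywhere on $\{u=0\}$.

Let $\zeta\geq0$ be a Lipschitz function with compact support in $D$, and let $g:[0,\infty)\to[0,\infty)$ be Lipschitz and piecewise $C^1$, with $g(0)=0$. We have $0\leq\zeta g(u)\leq\zeta_1u$ for some $\zeta_1\in C^\infty_c(D)$, and hence $\zeta g(u)\in W^{1,p}_0(\Om)$, by~\cite[Lemma 1.25]{HKM}. Since this function has compact support in $D$, it is admissible in the weak form of~\eqref{eq:pb}, and we get
\begin{equation}
\label{eq:test}
\int X\cdot\na\big(\zeta\,g(u)\big)\rmd y\,=\,0\,.
\end{equation}
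The choice $g(s)=\min\{s/t,1\}$ gives
\[
-\int\min\{u/t,1\}\,X\cdot\na\zeta\rmd y\,=\,\frac1t\int_{\{u<t\}}\zeta\,X\cdot\na u\rmd y\,\geq\,0\,.
\]
Letting $t\to0$, we see that $\dive X$ is a nonnegative distribution in $D$. This proves the existence of $\mu$. By mollification, formula~\eqref{eq:riesz} holds for all Lipschitz functions with compact support in $D$.

Only~\eqref{eq:X}, \eqref{eq:test} and the identity $\dive X=\mu$ will be used in the proof. These properties are preserved when $(u,X,\mu)$ is replaced by $(cu,c^{p-1}X,c^{p-1}\mu)$ with $c>0$, so we are free to normalize $\mu$.

\subsection{The Gaussian version of the Dimension Gap Theorem}

For $r>0$ we set
\[
\gamma_r(y)\,=\,(2\pi r^2)^{-n/2}\,{\rm e}^{-|y|^2/(2r^2)}\,,\qquad\gamma=\gamma_1\,.
\]
We identify a probability density $\rho$ with the corresponding measure, and write $\rho(E)=\int_E\rho\rmd y$.

\begin{theorem}[Dimension Gap Theorem, Gaussian Version]
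\label{thm:gauss}
Let $K\subset D$ be a compact set with $\mu(K)=1$, and let $\nu$ be the restriction of $\mu$ to $K$. Assume that, for some $\beta\in(0,1)$ and $C>0$,
\begin{equation}
\label{eq:frostman}
\|\nu*\gamma_r\|_\infty\,\leq\,C\,r^{-\beta}\qquad\hbox{for every }\ 0<r\leq1\,.
\end{equation}
Then $\beta>\exp(-3000\,\kappa^2)$ and $\beta>(400\,\kappa)^{-4n}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:gauss}]
Suppose that~\eqref{eq:density} fails. Then there are a compact set $K\subset D$ with $\mu(K)>0$ and a number $C_1$ such that $\mu(B(x,r))\leq C_1r^{n-b}$ for $x\in K$ and $r\leq1/C_1$. We normalize so that $\mu(K)=1$. The restriction $\nu$ of $\mu$ to $K$ then satisfies $\nu(B(y,s))\leq C_2s^{n-b}$ for all $y\in\R^n$ and $s>0$. Therefore
\[
\nu*\gamma_r(y)\,=\,(2\pi r^2)^{-n/2}\int_0^\infty\nu(B(y,s))\,\frac{s}{r^2}\,{\rm e}^{-s^2/(2r^2)}\rmd s\,\leq\,C_3\,r^{-b}.
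\]
This is~\eqref{eq:frostman} with $\beta=b$, which contradicts Theorem~\ref{thm:gauss}. The last assertion of Theorem~\ref{thm:main} follows because the set where a Radon measure has infinite upper $d$-dimensional density is $\Haus^d$-negligible, see~\cite[Theorem 6.9]{Mat}.
\end{proof}

In the rest of this section and in Section~\ref{sec:integral}, the assumptions of Theorem~\ref{thm:gauss} are in force. The letter $J$ denotes a large integer, which will tend to infinity after all the other parameters have been fixed. The constants $C$ and the symbols $O(1)$ and $o(J)$ may depend on those parameters, including $n$. All the other constants are written explicitly.

\subsection{Three preliminary estimates}

For $j\in\Z$ we define
\[
r_j=2^{-j},\qquad h_j=\sqrt3\,r_{j+1}\,,\qquad\rho_j=\nu*\gamma_{r_j}\,,
\]
so that $\rho_j=\rho_{j+1}*\gamma_{h_j}$. On $\R^n\times\R^n$ we consider the probability measure
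\[
{\rm d}\pi_j\,=\,\rho_{j+1}(y)\,\gamma(z)\rmd y\rmd z\,.
\]
Under $\pi_j$, the point $y$ has law $\rho_{j+1}$ and the point $y+h_jz$ has law $\rho_j$. We also introduce the probability densities $\sigma_j$ and the thresholds $\tau_j$, given by
\[
\sigma_j\,=\,\sum_{m\geq0}2^{-m-1}\rho_{j+m}\,,\qquad\tau_j\,=\,r_j\,\sigma_j^{1/p}.
\]
The series converges uniformly, by~\eqref{eq:frostman}. Since $2\sigma_j=\rho_j+\sigma_{j+1}$, at every point we have
\begin{equation}
\label{eq:geometric}
\rho_j\,\leq\,2\,\sigma_j\qquad\hbox{and}\qquad\tau_{j+1}\,\leq\,2^{-1/q}\,\tau_j\,.
\end{equation}
The geometric decay of the thresholds is the reason for using $\sigma_j$ in their definition. The first lemma shows that, on average, little changes from one scale to the next.

\begin{lemma}[Entropy estimate]
\label{lem:entropy}
The quantities
\[
\delta_j\,=\,\|\rho_j-\rho_{j+1}\|_1\qquad\hbox{and}\qquad\theta_j\,=\,\int\log^+\frac{\sigma_{j+1}(y)}{\sigma_j(y+h_jz)}\rmd\pi_j
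\]
satisfy
\[
\sum_{j=0}^{J-1}\delta_j\,\leq\,5\sqrt\beta\,J+o(J)\qquad\hbox{and}\qquad\sum_{j=0}^{J-1}\theta_j\,\leq\,9\sqrt\beta\,J+o(J)\,.
\]
\end{lemma}

\begin{proof}
As $\nu$ has compact support, the integrals $H_j=\int\rho_j\log\rho_j\rmd y$ are finite. Set
\[
\xi_j(y,z)\,=\,\log\frac{\rho_{j+1}(y)}{\rho_j(y+h_jz)}\,,\qquad e_j\,=\,\int\xi_j\rmd\pi_j\,=\,H_{j+1}-H_j\,.
\]
The number $e_j$ is the relative entropy of $\pi_j$ with respect to the probability density $\rho_j(y+h_jz)\gamma(z)$. Hence $e_j\geq0$, and Pinsker's inequality reads
\begin{equation}
\label{eq:pinsker}
\int\big\|\rho_j(\,\cdot+h_jz)-\rho_{j+1}\big\|_1\,\gamma(z)\rmd z\,\leq\,\sqrt{2e_j}\,.
\end{equation}
By~\eqref{eq:frostman} we have $H_{J+1}\leq\beta J\log2+O(1)$. Telescoping and the Cauchy--Schwarz inequality then give
\begin{equation}
\label{eq:sum_e}
\sum_{j=0}^{J}e_j\,\leq\,\beta J\log2+O(1)\,,\qquad\sum_{j=0}^{J}\sqrt{e_j}\,\leq\,\sqrt{\beta\log2}\,J+o(J)\,.
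\end{equation}

By~\eqref{eq:pinsker} and the triangle inequality, the mean of $\|\rho_j(\,\cdot+h_j(z-z'))-\rho_j\|_1$ with respect to $\gamma(z)\gamma(z')$ is at most $2\sqrt{2e_j}$. Thus $\|\rho_j*\gamma_{\sqrt2h_j}-\rho_j\|_1\leq2\sqrt{2e_j}$. Since $h_{j-1}=2h_j$, the density $\rho_{j-1}$ is obtained by convolving $\rho_j$ twice with $\gamma_{\sqrt2h_j}$. It follows that $\delta_{j-1}\leq4\sqrt{2e_j}$. As $4\sqrt{2\log2}<5$, the first claim is a consequence of~\eqref{eq:sum_e}.

Next, from $\sigma_j-\rho_j=\sum_{m\geq0}2^{-m-1}(\rho_{j+m+1}-\rho_{j+m})$ and $\delta_j\leq2$ we get
\begin{equation}
\label{eq:sum_sigma}
\sum_{j=0}^{J}\|\sigma_j-\rho_j\|_1\,\leq\,\sum_{j=0}^{J-1}\delta_j+O(1)\,\leq\,5\sqrt\beta\,J+o(J)\,.
\end{equation}
The subadditivity of $\log^+$ on products gives
\[
\theta_j\,\leq\,\int\rho_{j+1}\log^+\frac{\sigma_{j+1}}{\rho_{j+1}}\rmd y\,+\int\xi_j^+\rmd\pi_j\,+\int\rho_j\log^+\frac{\rho_j}{\sigma_j}\rmd y\,.
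\]
We use the inequality $\log^+s\leq(s-1)^+$ for each term. The first term is at most $\frac12\|\sigma_{j+1}-\rho_{j+1}\|_1$. The third one is at most $\|\sigma_j-\rho_j\|_1$, because $\rho_j\leq2\sigma_j$. For the second one, \eqref{eq:pinsker} yields
\[
\int\xi_j^+\rmd\pi_j\,=\,e_j+\int\xi_j^-\rmd\pi_j\,\leq\,e_j+\int({\rm e}^{-\xi_j}-1)^+\rmd\pi_j\,\leq\,e_j+\sqrt{e_j/2}\,.
\]
The second claim now follows from~\eqref{eq:sum_e} and~\eqref{eq:sum_sigma}, since $\beta\leq\sqrt\beta$ and $\frac{15}2+\log2+\sqrt{(\log2)/2}<9$.
\end{proof}

For a Borel function $\varphi$ on $\R^n$ we set
\[
\varphi^\sharp(y,z)\,=\,\sup_h\,\frac{|\varphi(y+hz)-\varphi(y)|}{h}\,,
\]
where $h$ ranges over the countable set formed by the numbers $r_j$ and $h_j$, $j\in\Z$. We denote by $\|\varphi^\sharp\|_p$ the $L^p$-norm with respect to $\gamma(z)\rmd y\rmd z$.

\begin{lemma}[Maximal estimate]
\label{lem:maximal}
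For every $\varphi\in W^{1,p}(\R^n)$ one has $\|\varphi^\sharp\|_p\leq q\sqrt p\,\|\na\varphi\|_p$.
\end{lemma}

\begin{proof}
Fix $z\neq0$. For almost every $y$,
\[
\varphi^\sharp(y,z)\,\leq\,\sup_{h>0}\,\frac1h\int_0^h|\na\varphi(y+sz)\cdot z|\rmd s\,.
\]
The one-sided Hardy--Littlewood maximal operator has norm at most $q$ on $L^p(\R)$, see~\cite{HL}. Applying this on each line parallel to $z$, we get
\[
\int\varphi^\sharp(y,z)^p\rmd y\,\leq\,q^p\int|\na\varphi(y)\cdot z|^p\rmd y\,.
\]
It remains to integrate in $z$, recalling that $\int|v\cdot z|^p\gamma(z)\rmd z\leq p^{p/2}|v|^p$ for every $v\in\R^n$.
\end{proof}

Since $\mu(K)=1$, we can fix $\chi\in C^\infty_c(D)$ such that $0\leq\chi\leq1$, $\chi=1$ on an open neighbourhood $U$ of $K$, and $\int\chi^p\rmd\mu\leq5/4$. We choose a finite nonnegative Borel representative of $u$ and define
\[
V\,=\,\chi\,\big(u^{1/q}-r_J\big)^+\,,\qquad f\,=\,\frac{\chi\,|\na u|}{\max\{u,r_J^q\}^{1/p}}\,,
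\]
both extended by zero outside $D$. These two functions depend on $J$, and $V\in W^{1,p}(\R^n)$. In $U$ we have $V+r_J=\max\{u,r_J^q\}^{1/q}$, so that~\eqref{eq:X} gives
\begin{equation}
\label{eq:factor}
|X|\,\leq\,\Lambda\,f^{p-1}\,(V+r_J)\qquad\hbox{almost everywhere in }U\,.
\end{equation}
The next lemma expresses the conservation of the flux through the level sets of $u$.

\begin{lemma}[Energy estimate]
\label{lem:energy}
For all sufficiently large $J$, one has
\begin{equation}
\label{eq:energy}
\|f\|_p^p\,\leq\,qJ\,,\qquad q^p\,\|\na V\|_p^p\,\leq\,qJ\,,\qquad\|V^\sharp\|_p\,\leq\,\sqrt p\,(qJ)^{1/p}\,,
\end{equation}
and moreover
\begin{equation}
\label{eq:trace}
\int V\rho_J\rmd y\,\leq\,C\,J^{1/p}\,r_J^{1-\beta/p}.
\end{equation}
\end{lemma}

\begin{proof}
We apply~\eqref{eq:test} with $\zeta=\chi^p$ and $g_J(s)=\int_0^s\max\{t,r_J^q\}^{-1}\rmd t$. In view of~\eqref{eq:X}, this gives
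\[
\|f\|_p^p\,\leq\,-\int g_J(u)\,X\cdot\na\chi^p\rmd y\,.
\]
For $s\geq r_J^q$ we have $g_J(s)=1+\log s+qJ\log2$. Hence $g_J(s)/(qJ)\to\log2$ for every $s>0$, and $0\leq g_J(s)/(qJ)\leq2+s$. Since $X$ vanishes almost everywhere on $\{u=0\}$, dominated convergence and~\eqref{eq:riesz} yield
\[
\limsup_{J\to\infty}\,\frac{\|f\|_p^p}{qJ}\,\leq\,\log2\int\chi^p\rmd\mu\,\leq\,\frac54\log2\,<\,1\,.
\]
Furthermore $q|\na V|\leq f+q\,u^{1/q}|\na\chi|$, and the last term is a function in $L^p$ that does not depend on $J$. This proves the first two inequalities in~\eqref{eq:energy}. The third one follows from Lemma~\ref{lem:maximal}.

To prove~\eqref{eq:trace}, we keep $J$ fixed and let $i\to\infty$. Then $V*\gamma_{r_i}\to V$ in $W^{1,p}(\R^n)$, and therefore
\[
0\,\leq\int V\rho_i\rmd y\,\leq\int\chi\,(V*\gamma_{r_i})\rmd\mu\,=\,-\int X\cdot\na\big(\chi\,(V*\gamma_{r_i})\big)\rmd y\,\longrightarrow\,-\int X\cdot\na(\chi V)\rmd y\,.
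\]
The limit vanishes by~\eqref{eq:test}. Consequently,
\[
\int V\rho_J\rmd y\,=\,\sum_{i\geq J}\int\big(V(y+h_iz)-V(y)\big)\rmd\pi_i\,\leq\,\sum_{i\geq J}h_i\,\|V^\sharp\|_p\,\|\rho_{i+1}\|_q\,.
\]
By~\eqref{eq:frostman} we have $\|\rho_{i+1}\|_q\leq\|\rho_{i+1}\|_\infty^{1/p}\leq C\,r_i^{-\beta/p}$, and~\eqref{eq:trace} follows by summing a geometric series.
\end{proof}

\section{Integral inequalities and proof of Theorem~\ref{thm:gauss}}
\label{sec:integral}

Throughout this section $J$ is so large that Lemma~\ref{lem:energy} applies. We set
\[
A_j\,=\,\{V>\tau_j\}\,,
\]
and we estimate the sum of the numbers $\rho_{j-\ell}(A_j)$ from above and from below. Here $\ell\geq0$ is a fixed integer. The choice $\ell=0$ will give the uniform gap, and a larger value will give the polynomial one.

\subsection{A monotonicity formula and the first integral inequality}

For a fixed $M\geq4\sqrt p$, we consider the quantities
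\[
\Phi_j\,=\,\int\log^+\Big(\frac{V}{M\tau_j}\Big)\,\rho_j\rmd y\,.
\]

\begin{proposition}[Monotonicity Formula]
\label{prop:monotonicity}
For $0\leq j<J$ one has
\begin{equation}
\label{eq:monotonicity}
\Phi_j+\frac14\,\rho_j\big(\{V>M\tau_j\}\big)\,\leq\,\Phi_{j+1}+\theta_j+\varepsilon_j\,,
\end{equation}
where $\theta_j$ is defined in Lemma~\ref{lem:entropy} and the numbers $\varepsilon_j\geq0$ satisfy
\begin{equation}
\label{eq:jumps}
\sum_{j=0}^{J-1}\varepsilon_j\,\leq\,\frac{8\,q^2\sqrt p}{M}\,J\,.
\end{equation}
\end{proposition}

\begin{proof}
Given $(y,z)$, we use the abbreviations
\[
a=V(y)\,,\qquad a'=V(y+h_jz)\,,\qquad T=M\tau_{j+1}(y)\,,\qquad T'=M\tau_j(y+h_jz)\,,
\]
and we set
\[
\Theta\,=\,\log^+\frac{\sigma_{j+1}(y)}{\sigma_j(y+h_jz)}\,,\qquad I\,=\,\log^+\frac{2\,a'}{3\max\{a,T\}}\,.
\]
The definition of the thresholds gives $\log(T'/T)\geq\log2-\Theta$. If $a'>T'$, it follows that
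\[
\log\frac{a'}{T'}\,=\,\log\frac{a'}{\max\{a,T\}}+\log^+\frac aT-\log\frac{T'}T\,\leq\,I+\log\frac32+\log^+\frac aT-\log2+\Theta\,.
\]
Since $\log(4/3)>1/4$, we deduce that
\[
\log^+\frac{a'}{T'}+\frac14\,\mathbf 1_{\{a'>T'\}}\,\leq\,\log^+\frac aT+\Theta+I\,,
\]
and this inequality is trivially true also when $a'\leq T'$. Integrating with respect to $\pi_j$, we obtain~\eqref{eq:monotonicity} with $\varepsilon_j=\int I\rmd\pi_j$.

To prove~\eqref{eq:jumps}, we decompose $I$ according to the levels of $V$ that are crossed, writing
\[
I\,=\,\int_0^\infty\mathbf 1_{\{T\leq t\}}\,\mathbf 1_{\{a\leq t,\ a'\geq3t/2\}}\,\frac{{\rm d}t}t\,.
\]
Let $V_t=\min\{(V-t)^+,t/2\}$. If $a\leq t$ and $a'\geq3t/2$, then $V_t(y+h_jz)-V_t(y)=t/2$, and so $2h_jV_t^\sharp(y,z)/t\geq1$. By~\eqref{eq:geometric} we also have $(2h_j)^p\rho_{j+1}\leq2\,(2\sqrt3)^p\,\tau_{j+1}^p$. Hence
\[
\varepsilon_j\,\leq\,2\,(2\sqrt3)^p\int_0^\infty\!\!\iint\mathbf 1_{\{M\tau_{j+1}(y)\leq t\}}\,\frac{\tau_{j+1}(y)^p}{t^p}\,V_t^\sharp(y,z)^p\,\gamma(z)\rmd y\rmd z\,\frac{{\rm d}t}t\,.
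\]
For fixed $y$ and $t$, the geometric decay in~\eqref{eq:geometric} gives
\[
\sum_j\mathbf 1_{\{M\tau_{j+1}(y)\leq t\}}\,\frac{\tau_{j+1}(y)^p}{t^p}\,\leq\,\frac{M^{-p}}{1-2^{1-p}}\,\leq\,2q\,M^{-p}.
\]
On the other hand, $\na V_t=\mathbf 1_{\{t<V<3t/2\}}\na V$ almost everywhere. Thus Lemma~\ref{lem:maximal} and~\eqref{eq:energy} imply that
\[
\int_0^\infty\|V_t^\sharp\|_p^p\,\frac{{\rm d}t}t\,\leq\,p^{p/2}\,q^p\,\log\frac32\ \|\na V\|_p^p\,\leq\,\frac12\,p^{p/2}\,qJ\,.
\]
Combining the last three inequalities, we arrive at
\[
\sum_{j=0}^{J-1}\varepsilon_j\,\leq\,2q^2\,\bigg(\frac{2\sqrt{3p}}{M}\bigg)^pJ\,\leq\,2q^2\,\frac{4\sqrt p}{M}\,J\,,
\]
where we used that $2\sqrt{3p}\leq4\sqrt p\leq M$ and $p>1$.
\end{proof}

\begin{corollary}[First Integral Inequality]
\label{cor:first}
Let $k$ and $\ell$ be nonnegative integers, with $2^{k/q}\geq4\sqrt p$. Then
\begin{equation}
\label{eq:first}
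\sum_{j=0}^{J-1}\rho_{j-\ell}(A_j)\,\leq\,\bigg[\Big(40+\frac52\,(k+\ell)\Big)\sqrt\beta+\frac{32\,q^2\sqrt p}{2^{k/q}}\bigg]\,J+o(J)\,.
\end{equation}
\end{corollary}

\begin{proof}
We take $M=2^{k/q}$ and first estimate $\Phi_J$. As $M\geq1$ and $\sigma_J\geq\rho_J/2$, we have
\[
\Phi_J\,\leq\,\int\log\Big(1+\frac V{r_J}\Big)\,\rho_J\rmd y+\int\rho_J\,\log^+\frac2{\rho_J}\rmd y\,.
\]
By Jensen's inequality and~\eqref{eq:trace}, the first integral is at most $\beta J+o(J)$. The second one is $O(1)$, because $\log^+(2/\rho_J)\leq|y|+2\,{\rm e}^{-|y|}/\rho_J$ and the first moments of the densities $\rho_J$ are bounded. Therefore $\Phi_J\leq\sqrt\beta\,J+o(J)$.

By~\eqref{eq:monotonicity}, the nonnegative numbers $\Phi_0,\dots,\Phi_J$ are all finite. We sum~\eqref{eq:monotonicity} over $j$ and use Lemma~\ref{lem:entropy} and~\eqref{eq:jumps}, obtaining
\begin{equation}
\label{eq:upper}
\sum_{j=0}^{J-1}\rho_j\big(\{V>M\tau_j\}\big)\,\leq\,\Big(40\sqrt\beta+\frac{32\,q^2\sqrt p}{M}\Big)\,J+o(J)\,.
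\end{equation}
Finally, \eqref{eq:geometric} gives $\tau_j\geq M\tau_{j+k}$, so that $A_j\subset\{V>M\tau_{j+k}\}$. Hence
\[
\rho_{j-\ell}(A_j)\,\leq\,\rho_{j+k}\big(\{V>M\tau_{j+k}\}\big)+\frac12\sum_{i=j-\ell}^{j+k-1}\delta_i\,.
\]
We sum over $0\leq j<J$. All the terms are bounded, so the shifts of the indices cost $O(1)$. Inequality~\eqref{eq:first} then follows from~\eqref{eq:upper} and Lemma~\ref{lem:entropy}.
\end{proof}

\subsection{The flux estimate and the second integral inequality}

We now show that the sets $A_j$ cannot be too sparse. Set
\begin{equation}
\label{eq:eta}
L\,=\,24\,\kappa\qquad\hbox{and}\qquad\eta\,=\,\frac1{16}\,2^{-n\ell}\,\exp\big(-4^{-\ell}L^2\big)\,.
\end{equation}

\begin{proposition}[Second Integral Inequality]
\label{prop:second}
For every integer $\ell\geq0$, one has
\begin{equation}
\label{eq:second}
\sum_{j=0}^{J-1}\rho_{j-\ell}(A_j)\,\geq\,\frac\eta2\,J-o(J)\,.
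\end{equation}
\end{proposition}

\begin{proof}
Consider the compact sets
\[
\Gamma_j\,=\,\big\{x\in K\,:\,(\mathbf 1_{A_j}*\gamma_{r_{j-\ell}})(x)\leq\eta\big\}\,,\qquad N_j\,=\,\big\{y\,:\,\dist(y,\Gamma_j)\leq Lr_j\big\}\,,
\]
with $N_j=\emptyset$ if $\Gamma_j=\emptyset$. By Fubini's Theorem,
\[
\rho_{j-\ell}(A_j)\,=\,\int\mathbf 1_{A_j}*\gamma_{r_{j-\ell}}\rmd\nu\,\geq\,\eta\,\big(1-\nu(\Gamma_j)\big)\,.
\]
Fix $j_0\geq0$, independent of $J$, such that $Lr_{j_0}<\dist(K,\R^n\setminus U)$. Then $N_j\subset U$ for $j\geq j_0$, and it is enough to prove that
\begin{equation}
\label{eq:goal}
\sum_{j=j_0}^{J-1}\nu(\Gamma_j)\,\leq\,\frac J2+o(J)\,.
\end{equation}

\smallskip
\emph{Step 1: a pointwise Hardy inequality.} Let
\[
G(y)\,=\,\int V^\sharp(y,z)\,\gamma(z)\rmd z\qquad\hbox{and}\qquad S\,=\,\sum_{j=0}^{J-1}\sigma_j*\gamma_{r_j}\,.
\]
We claim that, for $0\leq j<J$,
\begin{equation}
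\label{eq:hardy}
\frac{V(y)}{r_j}\,\leq\,4\,S(y)^{1/p}+2\,G(y)\qquad\hbox{for every }\ y\in N_j\,.
\end{equation}
For $0<r\leq R$, completing the square gives
\[
\int\frac{\gamma_r(w-y)^2}{\gamma_R(w-x)}\rmd w\,=\,\bigg(\frac{R^2}{r\sqrt{2R^2-r^2}}\bigg)^{\!n}\exp\frac{|x-y|^2}{2R^2-r^2}\,\leq\,\Big(\frac Rr\Big)^{\!n}\exp\frac{|x-y|^2}{R^2}\,.
\]
Given $y\in N_j$, we pick $x\in\Gamma_j$ with $|x-y|\leq Lr_j$, and we use this bound with $r=r_j$ and $R=r_{j-\ell}=2^\ell r_j$. The Cauchy--Schwarz inequality and~\eqref{eq:eta} yield
\[
\gamma\big(\{z\,:\,y+r_jz\in A_j\}\big)\,=\,\int_{A_j}\gamma_{r_j}(w-y)\rmd w\,\leq\,\Big(\eta\,2^{n\ell}\exp\big(4^{-\ell}L^2\big)\Big)^{1/2}=\,\frac14\,.
\]
Moreover, by Markov's inequality, the set $\{z:\sigma_j(y+r_jz)>4S(y)\}$ has $\gamma$-measure at most $1/4$. Hence, for all $z$ in a set of $\gamma$-measure at least $1/2$, we have
\[
V(y+r_jz)\,\leq\,\tau_j(y+r_jz)\,\leq\,4\,r_j\,S(y)^{1/p},
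\]
and therefore $V(y)/r_j\leq4S(y)^{1/p}+V^\sharp(y,z)$. Averaging over this set gives~\eqref{eq:hardy}.

\smallskip
\emph{Step 2: the flux through the sets $N_j$.} For $j\geq j_0$ with $\Gamma_j\neq\emptyset$, we insert in~\eqref{eq:riesz} the Lipschitz function
\[
\psi_j\,=\,\Big(1-\frac{\dist(\,\cdot\,,\Gamma_j)}{Lr_j}\Big)^+.
\]
Since $\psi_j\geq\mathbf 1_{\Gamma_j}$ and $\mu\geq\nu$, we obtain
\[
\nu(\Gamma_j)\,\leq\,\int\psi_j\rmd\mu\,\leq\,\frac1{Lr_j}\int_{N_j}|X|\rmd y\,.
\]
Let $y$ belong to at least one of the sets $N_{j_0},\dots,N_{J-1}$, and let $j(y)$ be the largest index for which this happens. Then $\sum_{j=j_0}^{J-1}\mathbf 1_{N_j}(y)/r_j\leq2/r_{j(y)}$. We combine this with~\eqref{eq:factor}, and we apply~\eqref{eq:hardy} at the single scale $j(y)$. As $r_J\leq r_{j(y)}$, the result is
\[
\sum_{j=j_0}^{J-1}\nu(\Gamma_j)\,\leq\,\frac{2\Lambda}L\int_Uf^{p-1}\,\big(4\,S^{1/p}+2\,G+1\big)\rmd y\,.
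\]
We have $\|S^{1/p}\|_p=J^{1/p}$, while~\eqref{eq:energy} gives $\|f^{p-1}\|_q\leq(qJ)^{1/q}$ and $\|G\|_p\leq\sqrt p\,(qJ)^{1/p}$. By H\"older's inequality,
\[
\sum_{j=j_0}^{J-1}\nu(\Gamma_j)\,\leq\,\frac{2\Lambda}L\,(qJ)^{1/q}\Big(4J^{1/p}+2\sqrt p\,(qJ)^{1/p}+|U|^{1/p}\Big)\,\leq\,\frac{12\,\Lambda q\sqrt p}{L}\,J+o(J)\,.
\]
Since $L=24\Lambda q\sqrt p$, this is~\eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gauss}}

Let $\ell$ be either $0$ or $\lceil\log_2L\rceil$, let $\eta$ be given by~\eqref{eq:eta}, and set
\[
k\,=\,\bigg\lceil q\,\log_2\frac{128\,q^2\sqrt p}{\eta}\bigg\rceil\,.
\]
Then $2^{k/q}\geq4\sqrt p$ and $32\,q^2\sqrt p\;2^{-k/q}\leq\eta/4$. We compare~\eqref{eq:first} with~\eqref{eq:second}, divide by $J$ and let $J\to\infty$. This gives
\begin{equation}
\label{eq:final}
\sqrt\beta\,\geq\,\frac{\eta}{160+10\,(k+\ell)}\,.
\end{equation}

It remains to evaluate the constants. The minimum of $p^{3/2}/(p-1)$ is $3\sqrt3/2$, so that $L>62$. Put $Q=1/\eta$. Since $n\geq2$, for both choices of $\ell$ we have $Q\geq16L^2$, and in particular $\sqrt Q>248$. Hence
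\[
q\,\leq\,\frac L{24}\,\leq\,\frac{\sqrt Q}{96}\,,\qquad128\,q^2\sqrt p\,\leq\,L^2\,\leq\,Q\,,\qquad2\log_2Q\,\leq\,\frac{\sqrt Q}5\,.
\]
It follows that $k\leq1+Q/480$ and $\ell\leq L\leq Q/900$. The denominator in~\eqref{eq:final} is therefore smaller than $Q$, and we conclude that $\beta>\eta^4$.

For $\ell=0$, this reads
\[
\beta\,>\,2^{-16}\,{\rm e}^{-4L^2}\,\geq\,{\rm e}^{-5L^2}\,\geq\,\exp(-3000\,\kappa^2)\,.
\]
For $\ell=\lceil\log_2L\rceil$ we have $L\leq2^\ell\leq2L$. As $16\,{\rm e}<7^n$, we get $\eta\geq(2L)^{-n}/(16\,{\rm e})\geq(14L)^{-n}$, and thus
\[
\beta\,>\,(14L)^{-4n}\,\geq\,(400\,\kappa)^{-4n}.
\]
This completes the proof of Theorem~\ref{thm:gauss}, and with it the proof of Theorem~\ref{thm:main}. \qed

\section{Consequences of the Dimension Gap Theorem}
\label{sec:consequences}

\subsection{Equilibrium and elliptic measures}

\begin{proof}[Proof of Corollary~\ref{cor:equilibrium}]
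Let $\varphi\in C^\infty_c(D)$ be equal to $1$ near $F$. The $p$-capacitary potential of $F$ in $D$ is the function $w\in\varphi+W^{1,p}_0(D\setminus F)$ that is $p$-harmonic in $D\setminus F$. It satisfies $0\leq w\leq1$, and the $p$-capacitary measure is $-\dive(|\na w|^{p-2}\na w)$. For $u=1-w$ and $\zeta\in C^\infty_c(D)$, we have
\[
\zeta u\,=\,\zeta(1-\varphi)+\zeta(\varphi-w)\,\in\,W^{1,p}_0(D\setminus F)\,.
\]
Thus $u$ solves~\eqref{eq:pb} with $\Om=D\setminus F$, and its Riesz measure is the capacitary measure. The claim is Theorem~\ref{thm:main}-(i) with $\Lambda=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:elliptic}]
Let $\Om_0$ be a bounded domain. For $\zeta\in C^\infty_c(\R^n)$, let $w_\zeta\in\zeta+W^{1,2}_0(\Om_0)$ be the solution of $\dive(A\na w_\zeta)=0$ in $\Om_0$. The elliptic measure with pole $x\in\Om_0$ is the probability measure $\omega^x$ on $\pa\Om_0$ such that $w_\zeta(x)=\int\zeta\rmd\omega^x$ for all such $\zeta$.

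Fix a closed ball $B\subset\Om_0$, and let $u\in W^{1,2}_0(\Om_0)$ solve $-\dive(A^T\na u)=\mathbf 1_B$ in $\Om_0$. Then $u$ is nonnegative, and it solves~\eqref{eq:pb} with $p=2$, $\A(x,\xi)=A(x)^T\xi$, $D=\R^n\setminus B$ and $\Om=\Om_0\setminus B$. For $\zeta\in C^\infty_c(D)$, we test the equation of $u$ with $w_\zeta-\zeta$ and the equation of $w_\zeta$ with $u$, obtaining
\[
\int_Bw_\zeta\rmd x\,=\,\int A^T\na u\cdot\na(w_\zeta-\zeta)\rmd x\,=\,-\int A^T\na u\cdot\na\zeta\rmd x\,=\,\int\zeta\rmd\mu\,.
\]
Therefore $\mu=\int_B\omega^x\rmd x$. A Borel set that carries $\mu$ must then carry $\omega^x$ for almost every $x\in B$. By the Harnack inequality the measures $\omega^x$ are mutually absolutely continuous, so the set carries $\omega^x$ for every $x\in\Om_0$. The claim follows from Theorem~\ref{thm:main}, since here $\kappa=2\sqrt2\,\Lambda$.
\end{proof}

\subsection{Growth at the boundary}

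\begin{proof}[Proof of Corollary~\ref{cor:vanishing}]
We use~\eqref{eq:test} with $g(s)=s$ and with $\zeta^p$ in place of $\zeta$. Together with~\eqref{eq:X} and H\"older's inequality, this gives the Caccioppoli inequality $\|\zeta\na u\|_p\leq p\Lambda\|u\na\zeta\|_p$. If the closure of $B(x,4r)$ is contained in $D$, we choose standard cut-off functions in~\eqref{eq:riesz} and in this inequality, and we find
\[
\mu(B(x,r))\,\leq\,\frac Cr\int_{B(x,2r)}|\na u|^{p-1}\rmd y\,\leq\,C\,r^{n-p}\,\bigg(r^{-n}\int_{B(x,4r)}u^p\rmd y\bigg)^{\frac{p-1}p}.
\]
Dividing by $r^{n-b}$ and applying~\eqref{eq:density}, we obtain the conclusion.
\end{proof}

\end{document}
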